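\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bc}{\mathbf{c}}

\title{Sparse Resonances and the Lifespan of Spherical Capillary Water Waves}
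\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that small oscillations of a weightless capillary drop persist beyond the time $\eps^{-1}$ given by the local theory. For every $\delta>0$, analytic data of size $\eps$ have lifespan at least $\eps^{-2+\delta}$. Gevrey data gain a smaller power of $\eps$, and sufficiently regular Sobolev data gain almost a logarithm. No symmetry or non-resonance condition is imposed. The equation has exact three-wave resonances, and it is not known whether they are finite in number. We bypass this question with a gap principle for integral points on the quadratic twists of an elliptic curve.
\end{abstract}
\maketitle

\section{Introduction}
Shao \cite{Shao} proved that the spherical capillary water waves equation is locally well-posed for small data in $H^{s+1/2}\times H^s$, $s>3$, as a first step towards its long-time dynamics. In this paper we extend the time of existence beyond the scale $\eps^{-1}$ that energy estimates give for data of size $\eps$.

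\subsection{The Equation for a Nearly Spherical Drop}
Consider an incompressible, irrotational perfect fluid with unit density and unit surface tension, subject to no external force. It fills the region
$$
\Omega_t=\{\varrho x:\ x\in\Sp,\ 0\le\varrho<\rho(t,x)\},\qquad \rho=1+\zeta .
$$
Its velocity is $\bar\nabla\Phi$, where $\bar\nabla$ is the Euclidean gradient and $\Phi$ is harmonic in $\Omega_t$. Put $\phi(t,x)=\Phi(t,\rho(t,x)x)$. With $\mathbf N$ the outer unit normal, the Dirichlet-Neumann operator is $D[\zeta]\phi=(\bar\nabla\Phi\cdot\mathbf N)/(x\cdot\mathbf N)$. The motion is governed by
\begin{equation}\label{EQ}\tag{EQ}
\left\{
\begin{aligned}
\partial_t\zeta&=D[\zeta]\phi,\\
\partial_t\phi&=-\frac{|\nabla\phi|^2}{2\rho^2}
+\frac{\big(\rho^2D[\zeta]\phi+\nabla\zeta\cdot\nabla\phi\big)^2}{2\rho^2(\rho^2+|\nabla\zeta|^2)}-H(\zeta)+p(t).
\end{aligned}\right.
\end{equation}
Here $\nabla$ is the gradient on $\Sp$, and $H(\zeta)$ is the sum of the principal curvatures, with $H(0)=2$. The constant $p(t)$ is chosen so that $\phi$ has mean zero. We call the initial data \emph{normalized} if
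\begin{equation}\label{Norm}
|\Omega_0|=\frac{4\pi}{3},\qquad \int_{\Omega_0}y\,dy=0,\qquad\int_{\Omega_0}\bar\nabla\Phi\,dy=0,\qquad \int_{\Sp}\phi=0 .
\end{equation}
These conditions only fix the unit of length, the inertial frame and the constant in $\Phi$.

\subsection{Resonances of the Rayleigh Frequencies}
Linearized at the round drop, spherical harmonics of degree $n\ge2$ oscillate with frequency
$$
\Lambda(n)=\sqrt{n(n-1)(n+2)} .
$$
The physical constants only rescale $\Lambda$, so resonances cannot be removed by excluding values of a parameter. The three-wave equation
\begin{equation}\label{3wave}
\Lambda(n_1)+\Lambda(n_2)=\Lambda(n_3)
\end{equation}
has the solutions $(5,5,8)$ and $(10,10,16)$; see \cite{NB,ShaoNotes}. To our knowledge, it is open whether it has finitely many solutions. Shao conjectured that, \emph{if} it does, the lifespan exceeds $\eps^{-1-\alpha}$ for some $\alpha>0$ \cite[Conjecture 2.3]{ShaoNotes}.

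\subsection{Main Results}
Write $\mathbf H^s=H^{s+1/2}(\Sp)\times H^s(\Sp)$. Our first theorem gives the conclusion of this conjecture for Gevrey data, without its Diophantine hypothesis.

\begin{theorem}\label{Thm1}
Fix $0<\gamma\le1$, $\sigma>0$, $\delta>0$ and $s\ge8$. For all sufficiently small $\eps$ the following holds. If $(\zeta_0,\phi_0)$ is normalized and
$$
\big\|e^{\sigma|\nabla|^\gamma}\zeta_0\big\|_{L^2}+\big\|e^{\sigma|\nabla|^\gamma}\phi_0\big\|_{L^2}\le\eps,
$$
then \eqref{EQ} has a unique solution in $C([-T,T];\mathbf H^s)$ with
$$
T=\eps^{-1-\gamma+\delta},
$$
and its $\mathbf H^s$ norm stays below $\eps^{1-\delta}$. In particular, analytic data have lifespan at least $\eps^{-2+\delta}$.
\end{theorem}

The time $\eps^{-2}$ is the one expected for a quadratic equation with \emph{no} three-wave resonance. For data of finite smoothness we obtain a smaller gain.

\begin{theorem}\label{Thm2}
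There is an absolute constant $C_*$ with the following property. Fix $0<\delta<1$ and $s\ge C_*/\delta$. If $\eps$ is sufficiently small, $(\zeta_0,\phi_0)$ is normalized and $\|(\zeta_0,\phi_0)\|_{\mathbf H^s}\le\eps$, then \eqref{EQ} has a unique solution in $C([-T,T];\mathbf H^s)$ with
$$
T=\eps^{-1}|\log\eps|^{1-\delta},
$$
and its $\mathbf H^s$ norm stays below $\eps^{1-\delta}$.
\end{theorem}

Both theorems rest on an arithmetic statement. For a squarefree $d\geq1$, let $\cN_d$ be the \emph{class} of those $n$ for which $\Lambda(n)$ is an integer multiple of $\sqrt d$. Let $\omega(m)$ be the number of distinct primes dividing $m$.

\begin{theorem}\label{Thm3}
There is an absolute constant $C$ such that, if $Y\ge16$ and $2\le n_1<\dots<n_q\le Y$ are elements of $\cN_d$ with $n_{j+1}\ge16n_j$, then
$$
q\le C\,\omega(6d)\log\log Y .
$$
\end{theorem}

We do not prove a power gain for Sobolev data, and we do not decide whether \eqref{3wave} has finitely many solutions. Our regularity assumptions are stronger than the condition $s>3$ of \cite{Shao}.

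\subsection{Earlier Work on Drops and on Periodic Water Waves}
Local existence for a capillary drop is due to Beyer and G\"unther \cite{BG}. For the general free boundary Euler equations see Coutand-Shkoller \cite{CS} and Shatah-Zeng \cite{SZ}, and for a continuation criterion see Julin-La Manna \cite{JL}. Baldi, Julin and La Manna constructed rotating waves, which are special global solutions, and proved analyticity and tame estimates for the Dirichlet-Neumann operator \cite{BJL,BJL2}. We know of no earlier lifespan bound beyond the order $\eps^{-1}$ for general small data.

More is known for flat periodic interfaces. On $\mathbb T^1$, almost global existence holds for almost every surface tension \cite{BD,BMM}. Berti, Feola and Franzoi \cite{BFF} reached the time $\eps^{-2}$ for every surface tension, using the finiteness of the set of three-wave resonances. On $\mathbb T^2$, Ionescu and Pusateri \cite{IP} reached $\eps^{-5/3+}$, and Feola, Montalto and Murgante \cite{FMM} recently reached $\eps^{-2}$. Both results are for Sobolev data and exclude a null set of parameters, which removes all three-wave resonances. On spheres, Delort \cite{Delort} treated quasi-linear Klein-Gordon equations, which have order one, for almost every mass.

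\subsection{Explanation of the Method}
The proof has three parts.

First, we confine the resonances. In an exact resonance of any order, the frequencies in each class $\cN_d$ cancel among themselves. This is the class decomposition used by Kartashova \cite{Kar} in wave turbulence. The danger is a long chain of resonances inside one class, carrying energy to high degree. Elements of $\cN_d$ are integral points on a quadratic twist of an elliptic curve. The known gap principles bound their number by an exponential in the rank (see \cite{HV,Choi}), which is too large for us. Theorem \ref{Thm3} counts scales instead, and is linear in the rank. It shows that the degrees $n\le N_0$ lie in a set of degrees $n\le N_0^K$ which is closed under resonances. This is done in Section \ref{Sec3}.

Second, in Section \ref{Sec4} we put the system truncated to degrees $n\le N$ in Birkhoff normal form. Combining a truncation, a normal form and a stability estimate is the Galerkin averaging scheme of Bambusi \cite{Bam}. Our class of polynomials is modelled on those of Delort-Szeftel \cite{DS} and Bambusi-Delort-Gr\'ebert-Szeftel \cite{BDGS}. As in \cite{BDGS,FMM}, we keep the terms that cannot move energy between high degrees. Each step then costs one derivative, so we can take $N$ almost as large as $\eps^{-1}$. For Gevrey data, the truncated solution has size about $\exp(-N^\gamma)$ at degree $N$.

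Third, in Section \ref{Sec5} we compare the true solution with the truncated one. The error grows roughly like $e^{C\eps t}$, so it stays small until $t\approx\eps^{-1}N^\gamma$. The energy estimates use the classical device of differentiating in time and taking the Hessian of the Hamiltonian as the energy. They need only one multilinear bound, proved in Section \ref{Sec2}, and no para-differential calculus.

\section{Preliminary: Hamiltonian Structure and Multilinear Estimates}\label{Sec2}

\subsection{Canonical Variables}
Let $\mu_0$ be the standard measure on $\Sp$. The energy $\mathbf E=\mathrm{Area}(\partial\Omega)+\frac12\int_\Omega|\bar\nabla\Phi|^2$ has first variation
$$
\int_{\Sp}\Big(D[\zeta]\phi\cdot\dot\phi+\big(H(\zeta)+\tfrac12|\bar\nabla\Phi|^2-\partial_\varrho\Phi\, D[\zeta]\phi\big)\dot\zeta\Big)\rho^2\,d\mu_0 .
$$
Set $h=(\rho^3-1)/3$, so that $\dot h=\rho^2\dot\zeta$ and the volume condition reads $\int h\,d\mu_0=0$. Then \eqref{EQ} is the Hamiltonian system $\partial_th=\delta\mathbf E/\delta\phi$, $\partial_t\phi=-\delta\mathbf E/\delta h$ on pairs $u=(h,\phi)$ of mean zero; see \cite{BG,BJL}.

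The modes of degree one have frequency zero. To avoid treating them separately, we put
$$
\bc=\int_\Omega y\,dy=\frac14\int_{\Sp}\rho^4x\,d\mu_0,\qquad \cH=\mathbf E-4\pi+\frac{3}{8\pi}|\bc|^2,
$$
and study the system
\begin{equation}\label{H}\tag{H}
\partial_th=\delta\cH/\delta\phi,\qquad\partial_t\phi=-\delta\cH/\delta h .
\end{equation}

\begin{lemma}\label{Same}
For normalized data, \eqref{EQ} and \eqref{H} have the same classical solutions.
\end{lemma}
\begin{proof}
For either system, Bernoulli's law on $\partial\Omega_t$ reads
$$
\partial_t\Phi+\tfrac12|\bar\nabla\Phi|^2=-H-\frac{3\alpha}{4\pi}\,\bc\cdot y+\text{const},
$$
with $\alpha=0$ for \eqref{EQ} and $\alpha=1$ for \eqref{H}. We have $\dot\bc=\int_\Omega\bar\nabla\Phi$. Since $\int_{\partial\Omega}H\mathbf N=0$, it follows that
$$
\ddot\bc=\int_{\partial\Omega}\big(\partial_t\Phi+\tfrac12|\bar\nabla\Phi|^2\big)\mathbf N=-\alpha\bc .
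$$
By \eqref{Norm}, $\bc\equiv0$ in both cases, and the two systems agree when $\bc=0$.
\end{proof}

For $n\ge1$, let $\cV_n$ be the space of pairs $u_n=(h_n,\phi_n)$ of spherical harmonics of degree $n$. Let $\Pi_n$ be the projection onto $\cV_n$; the symbols $\Pi_{\le N}$, $\Pi_{>N}$ and $\cV_{\le N}$ have the obvious meaning. Put $b_1=1$ and $b_n=(n-1)(n+2)$ for $n\ge2$, and define
$$
|u_n|^2=b_n\|h_n\|_{L^2}^2+n\|\phi_n\|_{L^2}^2,\qquad \cL u_n=(n\phi_n,-b_nh_n).
$$
We set $\Lambda(1)=1$ and add $n=1$ to the class $\cN_1$. Then $\cL$ is skew-symmetric, $\cL^2=-\Lambda(n)^2$ on $\cV_n$, and
\begin{equation}\label{LambdaSize}
n^3\le\Lambda(n)^2\le\tfrac98n^3\qquad(n\ge1).
\end{equation}

A function $\kappa:[0,\infty)\to[0,\infty)$ is \emph{admissible} if it is non-decreasing and subadditive. For such $\kappa$ we set
$$
\|u\|_{s,\kappa}^2=\sum_{n\ge1}n^{2s}e^{2\kappa(n)}|u_n|^2,\qquad\|u\|_s=\|u\|_{s,0}.
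$$
The space $\cX^s$ with norm $\|\cdot\|_s$ is the mean-zero part of $\mathbf H^{s+1/2}$. From now on, the bracket $\langle\cdot,\cdot\rangle$ and gradients of functionals refer to the inner product of $\cX^0$. The Hamiltonian vector field of a functional $P$ is then $X_P=\cL\nabla P$. Constants never depend on $\kappa$.

\subsection{Expansion of the Hamiltonian}
\begin{proposition}\label{Taylor}
For $\|u\|_2$ small, $\cH(u)=\frac12\|u\|_0^2+\sum_{k\ge3}\cH_k(u,\dots,u)$, where the $\cH_k$ are symmetric, rotation-invariant multilinear forms satisfying
\begin{equation}\label{Hk}
|\cH_k(v_1,\dots,v_k)|\le C^k\|v_1\|_0\|v_2\|_0\prod_{j\ge3}\|v_j\|_2 .
\end{equation}
\end{proposition}
\begin{proof}
The norms $\|\cdot\|_0$ and $\|\cdot\|_2$ are those of $H^1\times H^{1/2}$ and $H^3\times H^{5/2}$. Rotation invariance of the Taylor coefficients follows from that of $\cH$.

\textbf{Step 1: area and center of mass.} We have $\mathrm{Area}=\int(\rho^4+\rho^{-2}|\nabla h|^2)^{1/2}d\mu_0$ with $\rho=(1+3h)^{1/3}$. Thus the area and $\bc$ are integrals of convergent power series in $h$ and $|\nabla h|^2$. Estimating two factors in $L^2$ and the others in $L^\infty$ gives \eqref{Hk}. As $\int h=0$, there is no linear term. The quadratic terms are
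$$
\int_{\Sp}\big(\tfrac12|\nabla h|^2-h^2\big)d\mu_0+\frac3{8\pi}\Big|\int_{\Sp}hx\,d\mu_0\Big|^2=\frac12\sum_{n\geq1}b_n\|h_n\|_{L^2}^2 .
$$

\textbf{Step 2: a series for the kinetic energy.} As in \cite{BJL2}, we flatten the domain with a harmonic extension. Let $\tilde h,\tilde\phi$ be the harmonic extensions of $h,\phi$ to the unit ball $\mathbb B$. The map $\Xi(y)=(1+3\tilde h(y))^{1/3}y$ is a $C^1$ diffeomorphism from $\mathbb B$ onto $\Omega$. Write
$$
\det(D\Xi)\,(D\Xi)^{-1}(D\Xi)^{-\top}=I+\mathbf a .
$$
The symmetric matrix $\mathbf a$ is a power series in $(\tilde h,\bar\nabla\tilde h)$ with no constant term. By Cauchy's estimates, its coefficients of degree $p$ have $C^2(\overline{\mathbb B})$ norm at most $C^p$.

Let $\mathbb P$ be the orthogonal projection of $L^2(\mathbb B)^3$ onto $\bar\nabla H_0^1(\mathbb B)$. By elliptic regularity it is also bounded on $H^2(\mathbb B)^3$. Put $V=\bar\nabla\tilde\phi$ and $W=\bar\nabla(\Phi\circ\Xi)$. The Dirichlet problem for $\Phi$ says that $\mathbb P(I+\mathbf a)W=0$ and $\mathbb PW=W-V$. Hence $W=V-\mathbb P\mathbf aW$, and
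$$
\int_\Omega|\bar\nabla\Phi|^2=\big((I+\mathbf a)W,V\big)_{L^2}=\|V\|_{L^2}^2+\sum_{j\ge0}(-1)^j\big(\mathbf a(\mathbb P\mathbf a)^jV,V\big)_{L^2}.
$$
The first term equals $\sum n\|\phi_n\|_{L^2}^2$.

\textbf{Step 3: estimate of the series.} The part of degree $k$ is a sum of at most $C^k$ chains. A chain begins and ends with a field $\bar\nabla\tilde\phi$, and in between has multiplications and copies of $\mathbb P$. Each input $v$ enters through one of the functions $\tilde h,\partial_i\tilde h,\bar\nabla\tilde\phi$. These have $L^2(\mathbb B)$ norm $\lesssim\|v\|_0$ and $H^2(\mathbb B)$ norm $\lesssim\|v\|_2$.

Mark the positions of $v_1$ and $v_2$ in a chain. Since $\mathbb P$ is symmetric, the two portions outside the marks can be evaluated starting from the two ends. We estimate them in the algebra $H^2(\mathbb B)\subset L^\infty$. We put the marked factors in $L^2$, and bound the portion between them as an operator on $L^2$. This gives \eqref{Hk}.
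\end{proof}

Rotation invariance gives a \emph{selection rule}. The tensor product of harmonics of degrees $n_2,\dots,n_k$ contains no degree above $n_2+\dots+n_k$. Hence an invariant form vanishes on $\cV_{n_1}\times\dots\times\cV_{n_k}$ unless each $n_i$ is at most the sum of the others.

\subsection{Weighted Estimates}
\begin{lemma}\label{Multi}
Let $B$ be a rotation-equivariant $p$-linear map, $p\ge2$, and let $m,\nu\ge0$. Suppose that for $v_i\in\cV_{n_i}$ with $n_a=\max_{1\le i\le p} n_i$, and for every $n_0$,
$$
|\Pi_{n_0}B(v_1,\dots,v_p)|\le A\,n_a^m|v_a|\prod_{i\ne a}n_i^\nu|v_i| .
$$
Then for $s\ge0$ and admissible $\kappa$,
$$
\|B(v_1,\dots,v_p)\|_{s,\kappa}\le C_sC^pA\sum_{a=1}^p\|v_a\|_{s+m,\kappa}\prod_{i\ne a}\|v_i\|_{\nu+2,\kappa}.
$$
If $s+m\le\nu+2$, the sum may be replaced by any one of its terms.
\end{lemma}
\begin{proof}
Consider the contribution where $n_a$ is largest, and fix the other $n_i$. By the selection rule, $|n_0-n_a|\le\sum_{i\ne a}n_i\le p\prod_{i\ne a}n_i$, and
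$$
n_0^se^{\kappa(n_0)}\le p^sn_a^s\prod_{i=1}^pe^{\kappa(n_i)} .
$$
Schur's test in $(n_0,n_a)$ therefore costs a factor $3p\prod_{i\ne a}n_i$. We then sum over the other indices using $\sum_nn^{\nu+1}e^{\kappa(n)}|\Pi_nv|\le C\|v\|_{\nu+2,\kappa}$. This proves the first claim.

For the second, let $b$ be the index of the chosen term. In the contribution where $n_a$ is largest and $a\neq b$, insert the factor $(n_a/n_b)^{\nu+2-s-m}\ge1$. This exchanges the norms of $v_a$ and $v_b$.
\end{proof}

Write $X=X_\cH$ as $X(u)=\cL u+\sum_{p\ge2}X_p(u,\dots,u)$ with $X_p$ symmetric. Apply \eqref{Hk} with the output and the largest input in the first two slots. This shows that $X_p$ satisfies Lemma \ref{Multi} with $m=3/2$, $\nu=2$ and $A=C^p$. So there is $c>0$ such that, for real or complex $u$,
\begin{equation}\label{Xest}
\|X(u)-\cL u\|_{s,\kappa}\le C_s\|u\|_{4,\kappa}\|u\|_{s+3/2,\kappa}\qquad\text{if }\|u\|_{4,\kappa}\le c .
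\end{equation}
By \eqref{Hk} again, the Hessian $\cA(u)$ of $\cH$ is a symmetric operator on $\cX^0$, and for $\|u\|_2\le c$,
\begin{equation}\label{Hess}
\|\cA(u)-I\|\le\tfrac12,\qquad\|D\cA(u)v\|\le C\|v\|_2,\qquad\cH(u)\simeq\|u\|_0^2 .
\end{equation}
The \emph{truncated system} is the Hamiltonian system of the restriction of $\cH$ to $\cV_{\le N}$:
\begin{equation}\label{HN}\tag{H$_N$}
\partial_tu=\Pi_{\le N}X(u),\qquad u\in\cV_{\le N}.
\end{equation}
The case $N=\infty$ is \eqref{H}.

\section{Arithmetic of the Rayleigh Frequencies}\label{Sec3}

\subsection{A Gap Principle}
Let $E$ be the elliptic curve $y^2=x(x-1)(x+2)$. For squarefree $d\geq1$, let $\Gamma_d$ consist of the origin and the points of $E$ with $x\in\mathbb Q$ and $y\in\sqrt d\,\mathbb Q$. The map $(x,y)\mapsto(dx,d^{3/2}y)$ identifies $\Gamma_d$ with the group of rational points of $y^2=x(x-d)(x+2d)$. We use two standard facts.
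\begin{itemize}
\item Complete $2$-descent \cite[Proposition X.1.4]{Sil} embeds $\Gamma_d/2\Gamma_d$ in $\mathsf Q\times\mathsf Q$, where $\mathsf Q\subset\mathbb Q^*/\mathbb Q^{*2}$ is generated by $-1$ and the primes dividing $6d$. Since $\Gamma_d$ has four points of order dividing $2$, its rank $r_d$ is at most $2\omega(6d)$.
\item The canonical height $\hat h$ is a quadratic form on $E(\overline{\mathbb Q})$, and it differs from half the logarithmic height of $x$ by a bounded function. Moreover $\hat h^{1/2}$ defines a Euclidean norm on $\Gamma_d\otimes\mathbb R$ \cite[Section VIII.9]{Sil}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{Thm3}]
The idea is that points on different scales have distinct subset sums, and that these sums must fit in a small ball of $\Gamma_d$.

\textbf{Step 1: points of bounded height.} Only finitely many points of $E$ have rational $x$ and $\hat h\le1$. Let $C_0$ be their number; it does not depend on $d$. Among the points of $\Gamma_d$ with $\hat h^{1/2}\le R$, choose a maximal family with mutual distances greater than $1$. By comparison of volumes it has at most $(1+2R)^{r_d}$ members. Therefore
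\begin{equation}\label{Count}
\#\{P\in\Gamma_d:\ \hat h(P)^{1/2}\le R\}\le C_0(1+2R)^{2\omega(6d)} .
\end{equation}

\textbf{Step 2: distinct subset sums.} For $x\ge1$, put $z(x)=\int_x^\infty\big(t(t-1)(t+2)\big)^{-1/2}dt$. Integration of the invariant differential identifies the identity component of $E(\mathbb R)$ with the group $\mathbb R/2z(1)\mathbb Z$. The point $P_j=(n_j,\Lambda(n_j))\in\Gamma_d$ corresponds to $z(n_j)$.

For $t\ge2$ we have $t^3\le t(t-1)(t+2)\le\frac98t^3$. Hence $z(n_{j+1})\le\frac14(\frac98)^{1/2}z(n_j)<\frac13z(n_j)$. It follows that the sums $\sum_{j\in J}z(n_j)$, for $J\subset\{1,\dots,q\}$, are distinct real numbers. They lie in $[0,\frac32z(n_1)]\subset[0,2z(1))$. So the $2^q$ points $\sum_{j\in J}P_j$ are distinct.

\textbf{Step 3: comparison.} We have $q\le\log Y$ and $\hat h(P_j)\le C\log Y$. By the triangle inequality, every subset sum has $\hat h^{1/2}\le C(\log Y)^{3/2}$. Now \eqref{Count} gives $2^q\le C_0(C\log Y)^{3\omega(6d)}$, and we take logarithms.
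\end{proof}

\subsection{Sets of Degrees Closed under Resonance}
For $k\ge3$, degrees $\bn=(n_1,\dots,n_k)$ and signs $\be\in\{\pm1\}^k$, set
$$
\Theta(\bn,\be)=\sum_{j=1}^ke_j\Lambda(n_j).
$$
We call $(\bn,\be)$ \emph{resonant} if $\Theta=0$. We write $\mu_1\ge\mu_2\ge\dots\ge\mu_k$ for the entries of $\bn$ in decreasing order.

\begin{proposition}\label{Closed}
For each $r\ge3$ there is $K=K(r)>1$ such that, for all large $N_0$, there is a set $S$ of degrees with
$$
\{n\le N_0\}\subset S\subset\{n\le N_0^K\}
$$
and the following property. Suppose $(\bn,\be)$ is resonant, $k\le r$, and at most two entries lie outside $S$. Then either no entry lies outside $S$, or exactly two do and they have opposite signs.
\end{proposition}
\begin{proof}
Put $g=16r$ and let $d\le2N_0^3$ be squarefree. We claim that there is $Y_d\in[N_0,N_0^K]$ with $\cN_d\cap(Y_d,gY_d]=\emptyset$.

Suppose not. Then $\cN_d$ meets every interval $(g^{2j}N_0,g^{2j+1}N_0]$ contained in $[N_0,N_0^K]$. This produces a sequence as in Theorem \ref{Thm3}, with $Y=N_0^K$ and
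$$
q\ge\frac{(K-1)\log N_0}{2\log g}-1 .
$$
On the other hand, $\omega(6d)\le C\log N_0/\log\log N_0$, and $\log\log Y\le2\log\log N_0$ once $\log N_0\ge K$. So Theorem \ref{Thm3} gives $q\le C_1\log N_0$, where $C_1$ is independent of $K$. This is a contradiction for $K=1+4C_1\log g$ and $N_0$ large.

Let $S$ be the union of the sets $\cN_d\cap[1,Y_d]$ over $d\le2N_0^3$. It contains every $n\le N_0$, by \eqref{LambdaSize}.

The square roots of distinct squarefree integers are linearly independent over $\mathbb Q$. So in a resonance, the entries from each class contribute zero to $\Theta$. Suppose that a class $\cN_d$ contains an entry $n\notin S$, and that all its entries outside $S$ have the same sign. Then $\Lambda(n)$ is at most the sum of the frequencies of the entries in $\cN_d\cap S$. This forces $d\le2N_0^3$ and $n^{3/2}\le2rY_d^{3/2}$, which contradicts $n>gY_d$. The stated property follows.
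\end{proof}

\subsection{Small Divisors}
From now on $N_1=N_0^K$. We call $(\bn,\be)$ \emph{diagonal} if $\mu_1>N_1$ and two entries equal to $\mu_1$ have opposite signs.

\begin{lemma}\label{Divisor}
There are $c,C,\nu>0$, depending only on $r$, with the following property. If $k\le r$ and $(\bn,\be)$ is not diagonal, then
$$
\text{either}\quad\Theta=0\ \text{ and }\ \mu_1\le C(N_1+\mu_3^3),\qquad\text{or}\quad|\Theta|\ge c\,\mu_1^{1/2}(N_1\mu_3)^{-\nu}.
$$
\end{lemma}
\begin{proof}
If $\mu_1>N_1$, the two largest entries do not cancel. They contribute at least $\Lambda(\mu_1)-\Lambda(\mu_1-1)\gtrsim\mu_1^{1/2}$ in absolute value, while the others contribute $O(\mu_3^{3/2})$. Thus $|\Theta|\ge c\mu_1^{1/2}$ when $\mu_1>C(N_1+\mu_3^3)$.

In the remaining range we use that $\Theta$ is an algebraic integer of degree at most $2^k$. Its conjugates are bounded by $k\Lambda(\mu_1)$. If $\Theta\ne0$, its norm is a non-zero integer, so $|\Theta|\ge(k\Lambda(\mu_1))^{-2^k}$. This suffices, since now $\mu_1\lesssim N_1\mu_3^3$.
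\end{proof}

\section{Normal Form of the Truncated System}\label{Sec4}
Fix $r\ge3$, let $S$ be the set of Proposition \ref{Closed}, and put $N_2=N_1^4$. We work on $\cV_{\le N}$ with $N$ finite. Constants may depend on $r$, but not on $N$ or $N_0$.

\subsection{Order of a Polynomial}
We identify a homogeneous polynomial $P$ with its symmetric multilinear form. We write $\|P\|_\bn$ for the norm of this form on $\cV_{n_1}\times\dots\times\cV_{n_k}$.

\begin{definition}
Let $k\ge3$ and $m\ge1$. A real, rotation-invariant homogeneous polynomial $P$ of degree $k$, which may depend on $N$ and $N_0$, has \emph{order} $m$ if there are $C,\nu$ such that
$$
\|P\|_\bn\le C(N_1\mu_3)^\nu\mu_1^{m-3/2}\qquad\text{for all }\bn .
$$
\end{definition}

By \eqref{Hk}, each $\cH_k$ has order $3/2$. The Poisson bracket is $\{P,Q\}=\langle\nabla P,\cL\nabla Q\rangle$.

\begin{lemma}\label{Bracket}
If $P$ and $Q$ have orders $m$ and $m'$, then $\{P,Q\}$ has order $m+m'$.
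\end{lemma}
\begin{proof}
The norm $\|\{P,Q\}\|_\bn$ is bounded by a finite sum, over the splittings of $\bn$ into two groups $\bn'$ and $\bn''$, of
$$
C\sum_p p^{3/2}\|P\|_{(\bn',p)}\|Q\|_{(\bn'',p)} .
$$
At most two entries of $\bn$ exceed $\mu_3=\mu_3(\bn)$, so one of the groups contains at most one such entry. The selection rule then confines $p$ within $C\mu_3$ of the largest entry of that group. Hence there are $O(\mu_3)$ non-zero terms, and $p\le C\mu_1(\bn)$.

Next, $\mu_3(\bn',p)\le C\mu_3$. This is clear if at most one entry of $\bn'$ exceeds $\mu_3$. If two do, then no entry of $\bn''$ does, and $p\le C\mu_3$. The same bound holds for $(\bn'',p)$. Finally,
$$
p^{3/2}\mu_1(\bn',p)^{m-3/2}\mu_1(\bn'',p)^{m'-3/2}\le\mu_1(\bn',p)^{m-3/4}\mu_1(\bn'',p)^{m'-3/4}\le C\mu_1(\bn)^{m+m'-3/2}.\qedhere
$$
\end{proof}

The complexification of $\cV_n$ is the orthogonal sum of the eigenspaces $\cV_n^\pm$ of $\cL$, with eigenvalues $\pm i\Lambda(n)$. The \emph{block} $(\bn,\be)$ of $P$ is its restriction to $\prod_j\cV_{n_j}^{e_j}$. For any real sequence $\lambda$,
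\begin{equation}\label{Block}
P\mapsto\Big\{P,\ \sum_n\frac{\lambda(n)}{2\Lambda(n)}|u_n|^2\Big\}\quad\text{multiplies the block }(\bn,\be)\text{ by }\ i\sum_je_j\lambda(n_j).
\end{equation}
For $\lambda=\Lambda$ the quadratic form is $\cH_2=\frac12\|u\|_0^2$, and the factor is $i\Theta$.

\subsection{The Canonical Transformation}
\begin{lemma}\label{NF}
There are an exponent $\nu=\nu(r)\ge2$, a canonical transformation $\cT$, and a polynomial $Z=Z_3+\dots+Z_r$ with the following properties. Each $Z_k$ has degree $k$ and order $k-3/2$, with exponent $\nu$, and each of its non-zero blocks is diagonal or resonant.

Moreover, put $R=N^{-1}N_1^{-\nu-1}$. Let $s\ge\nu+2$, let $\kappa$ be admissible, and let $N_0$ be large in terms of $r,s$. Then
\begin{equation}\label{Near}
\|\cT^{\pm1}u-u\|_{s,\kappa}\le R^{-1}\|u\|_{s,\kappa}^2\qquad\text{for }\|u\|_{s,\kappa}\le R .
\end{equation}
In the variable $v=\cT^{-1}u$, and for $\|v\|_{s,\kappa}\le R/2$, the system \eqref{HN} becomes
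\begin{equation}\label{NewEq}
\partial_tv=\cL v+X_Z(v)+\cR(v),\qquad\|\cR(v)\|_{s,\kappa}\le C_sN^{3/2}\|v\|_{s,\kappa}\big(\|v\|_{s,\kappa}/R\big)^{r-1}.
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1: the generators.} We treat $k=3,\dots,r$ in turn. We keep the property that, for $3\le j\le r$, the term of degree $j$ of the current Hamiltonian has order $j-3/2$. It holds for $\cH$.

Write the term of degree $k$ as $Z_k+P$, where $Z_k$ collects the diagonal and the resonant blocks. Define $\chi_k$ by dividing each block of $P$ by $i\Theta$. Then $\chi_k$ is real and invariant, and $\{\cH_2,\chi_k\}=-P$. By Lemma \ref{Divisor}, it has order $k-2$.

Composing with the time-one flow of $\chi_k$ transforms the Taylor series by $\exp\{\cdot,\chi_k\}$. This removes $P$ and changes no other term of degree at most $k$. By Lemma \ref{Bracket}, each further bracket raises both the degree and the order by $k-2$. So the property persists.

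Let $\cT$ be the composition of these flows. Then $\cH\circ\cT=\cH_2+Z+O(v^{r+1})$. Choose one exponent $\nu$ valid for all $\chi_k$ and $Z_k$.

\textbf{Step 2: the flows.} Write $\|\cdot\|=\|\cdot\|_{s,\kappa}$. Since $\mu_1\le N$, Lemma \ref{Multi} applies to $X_{\chi_k}$ with $m=0$ and $A=CN_1^\nu N^{k-2}$. On the complex ball $\|u\|\le5R$ we obtain
$$
\|X_{\chi_k}(u)\|\le C_sN_1^\nu N^{k-2}\|u\|^{k-1}\le C_sN_1^{-1}R^{-1}\|u\|^2 .
$$
For large $N_0$, the maps $\cT^{\pm1}$ are therefore holomorphic on the ball of radius $4R$, and satisfy the inequality in \eqref{Near} there. By Cauchy's estimate, $D\cT^{-1}$ is bounded on the ball of radius $2R$.

\textbf{Step 3: the remainder.} The new vector field is $D\cT^{-1}(\cT v)\,\Pi_{\le N}X(\cT v)$. It is holomorphic for $\|v\|\le R$, and bounded there by $C_sN^{3/2}R$ because of \eqref{Xest}. Its Taylor polynomial of degree $r-1$ is $\cL+X_Z$. Cauchy's estimate for the remainder gives \eqref{NewEq}.
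\end{proof}

\subsection{An Almost Conserved Quantity}
Let $s\ge s_1(r):=3(\nu+2r+2)$, and let $\kappa$ be admissible with $\kappa(N_2)\le1$. Put $w(n)=n^se^{\kappa(n)}$ and $n^*=\max(n,N_2)$. Define
$$
\cI(v)=\sum_n\frac{\lambda(n)}{\Lambda(n)}|v_n|^2,\qquad
\lambda(n)=\begin{cases}0,&n\in S,\\ \Lambda(n^*)w(n^*)^2,&n\notin S.\end{cases}
$$
Let $v^\perp$ be the part of $v$ with degrees outside $S$. Then
\begin{equation}\label{Icomp}
\|v^\perp\|_{s,\kappa}^2\le\cI(v)\le CN_2^{2s+2}\|v^\perp\|_{s,\kappa}^2 .
\end{equation}
The next lemma is where the arithmetic enters. Its bound is cubic in $v^\perp$ and involves no power of $N$.

\begin{lemma}\label{Action}
If $\|v\|_{s,\kappa}\le1$, then $|\{\cI,Z\}(v)|\le C_sN_2^{3s}\,\cI(v)^{3/2}$.
\end{lemma}
\begin{proof}
By \eqref{Block}, a block of $Z_k$ contributes only if $\theta:=\sum_je_j\lambda(n_j)\ne0$. We show that such a block has at least three entries outside $S$, and that
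\begin{equation}\label{theta}
|\theta|\le C_sN_2^{2s+2}N_1^{s}\,\mu_1^{3/2-s/3}\prod_{j}w(n_j).
\end{equation}
We use the bound $\lambda(n)\le CN_2^{2s+2}n^{3/2}w(n)^2$.

\textbf{Case 1: the block is diagonal.} The two entries equal to $\mu_1$ lie outside $S$ and cancel in $\theta$. So a third entry lies outside $S$, and $|\theta|\le CN_2^{2s+2}\mu_3^{3/2}w(\mu_3)^2$. Since $w(\mu_2)=w(\mu_1)\ge\mu_1^s$, we have $w(\mu_3)^2\le\mu_1^{-s}\prod_jw(n_j)$. This gives \eqref{theta}.

\textbf{Case 2: the block is resonant and not diagonal.} Lemma \ref{Divisor} gives $\mu_1\le C(N_1+\mu_3^3)$. Suppose that at most two entries lie outside $S$. Then $\mu_3\le N_1$, so $\mu_1\le N_2$, and $\lambda$ takes a single value on the entries outside $S$. By Proposition \ref{Closed}, $\theta=0$. Hence at least three entries lie outside $S$.

The selection rule gives $w(\mu_1)\le k^sw(\mu_2)\prod_{j\ge3}e^{\kappa(\mu_j)}$. Therefore
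$$
w(\mu_1)^2\le C_s\mu_3^{-s}\prod_jw(n_j)\le C_sN_1^s\mu_1^{-s/3}\prod_jw(n_j),
$$
and \eqref{theta} follows again.

Now $\|Z_k\|_\bn\le CN_1^\nu\mu_1^{\nu+k-3}$. By the choice of $s_1$, the block contributes at most
$$
C_sN_2^{3s}\mu_1^{-r-2}\prod_jw(n_j)|v_{n_j}|\le C_sN_2^{3s}\mu_1^{-r-2}\|v^\perp\|_{s,\kappa}^3 .
$$
The sum of $\mu_1^{-r-2}$ over all $\bn$ converges, and \eqref{Icomp} finishes the proof.
\end{proof}

\begin{proposition}\label{Trunc}
Fix $r\ge3$ and $s\ge s_1(r)$. There is $a=a(r,s)$ such that the following holds for every $s'\ge s$ and all $M$ large in terms of $r,s,s'$. Let $\kappa\le\kappa'$ be admissible with $\kappa(M)\le1$. Suppose that $0<\eps\le1$, $0<\tau\le1/M$ and $N$ satisfy
\begin{equation}\label{Hyp}
\sup_{n>M^{1/a}}n^{s-s'}e^{\kappa(n)-\kappa'(n)}\le\tau,\qquad N^{3/2}(\eps NM)^{r-1}\le\eps\tau^2 .
\end{equation}
Then the solution of \eqref{HN} with $\|u(0)\|_{s',\kappa'}\le\eps$ satisfies
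$$
\|u(t)\|_{s,\kappa}\le M\eps\qquad\text{for }|t|\le(M\eps\tau)^{-1}.
$$
\end{proposition}
\begin{proof}
Take $a=12K(3s+1)$ and $N_0=M^{1/a}$. Then $M_1:=M^{1/3}$ equals $N_2^{3s+1}$. For large $M$, it exceeds the constants in \eqref{Icomp} and Lemma \ref{Action}, and $R\ge(NM_1)^{-1}$. Note that \eqref{Hyp} implies $\eps NM\le1$. Write $\|\cdot\|=\|\cdot\|_{s,\kappa}$ and $v=\cT^{-1}u$.

By \eqref{Near} for the pair $(s',\kappa')$, we have $\|v(0)\|_{s',\kappa'}\le2\eps$. As $S$ contains all $n\le N_0$, this gives $\|v^\perp(0)\|\le2\eps\tau$. Hence $\cI(v(0))\le4M_1^2\eps^2\tau^2$.

Consider a time interval containing $0$, with $|t|\le(M\eps\tau)^{-1}$, on which
\begin{equation}\label{Boot}
\|v\|\le M_1\eps,\qquad\cI(v)\le16M_1^2\eps^2\tau^2 .
\end{equation}
By \eqref{NewEq} and \eqref{Hyp}, $\|\cR(v)\|\le M_1^2\eps^2\tau^2$. The linear flow preserves $\cI$. So Lemma \ref{Action} yields
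$$
\Big|\frac{d\cI}{dt}\Big|\le M_1\cI^{3/2}+2M_1\cI^{1/2}\|\cR(v)\|\le72M_1^4\eps^3\tau^3 .
$$
Integrating, we get $\cI\le(4M_1^2+72M_1)\eps^2\tau^2\le9M_1^2\eps^2\tau^2$. In particular $\|v^\perp\|\le\eps$.

The degrees in $S$ are controlled by conservation of $\cH$, which gives $\|u\|_0\le C\eps$ by \eqref{Hess}. By \eqref{Near}, $\|u-v\|\le NM\eps^2\le\eps$. Since $S\subset[1,N_1]$ and $\kappa(N_1)\le1$,
$$
\|v\|\le eN_1^s\|v\|_0+\|v^\perp\|\le CN_1^s\eps\le\tfrac12M_1\eps .
$$
Both bounds in \eqref{Boot} have been strictly improved. By continuity they hold for all $|t|\le(M\eps\tau)^{-1}$, and so $\|u\|\le M\eps$.
\end{proof}

\section{Energy Estimates and Long-time Existence}\label{Sec5}
In this section all constants are independent of the levels of truncation $N$ and $L$. The estimates are written for $t\ge0$; negative times are identical.

\subsection{Two Energy Estimates}
\begin{lemma}\label{Weak}
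Let $N\le L\le\infty$. Let $\bar u$ and $u$ be solutions of $(\mathrm H_N)$ and $(\mathrm H_L)$ in $C([0,T];\cX^7)$, both of norm at most $\beta$, with $\beta$ small. Then
$$
\|(u-\bar u)(t)\|_0\le Ce^{C\beta t}\Big(\|(u-\bar u)(0)\|_0+\int_0^t\|\Pi_{>N}X(\bar u)\|_0\,dt'\Big).
$$
The integral is absent if $N=L$.
\end{lemma}
\begin{proof}
Put $v=u-\bar u$ and $\cA_t=\int_0^1\cA(\bar u+\theta v)\,d\theta$. Then
$$
\partial_tv=\cL\Pi_{\le L}\cA_tv+f,\qquad f=(\Pi_{\le L}-\Pi_{\le N})X(\bar u).
$$
By \eqref{Xest} and \eqref{Hess}, $\|\partial_t\cA_t\|\le C\beta$ and $\langle\cA_tv,v\rangle\simeq\|v\|_0^2$. Since $\cL\Pi_{\le L}$ is skew-symmetric,
$$
\frac d{dt}\langle\cA_tv,v\rangle=\langle(\partial_t\cA_t)v,v\rangle+2\langle\cA_tv,f\rangle .
$$
Gr\"onwall's inequality concludes the proof.
\end{proof}

By a continuity argument, a solution of \eqref{H} that is small in $\cX^7$ is unique among all solutions in $C_t\cX^7$ with the same data.

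\begin{lemma}\label{Tame}
Let $l\ge5$ be an integer and $L<\infty$. Suppose $u$ solves $(\mathrm H_L)$ on $[0,T]$ with $\|u\|_7\le\beta$, where $\beta$ is small in terms of $l$. Then
$$
\|u(t)\|_{3l/2}\le C_le^{C_l\beta t}\|u(0)\|_{3l/2}.
$$
\end{lemma}
\begin{proof}
Write $u^{(j)}=\partial_t^ju$. Differentiating the equation gives
\begin{equation}\label{Leib}
u^{(j+1)}=\cL u^{(j)}+\sum_{p\ge2}\ \sum_{j_1+\dots+j_p=j}\frac{j!}{j_1!\cdots j_p!}\,\Pi_{\le L}X_p\big(u^{(j_1)},\dots,u^{(j_p)}\big).
\end{equation}
The multinomial coefficients add up to $p^j$. We shall use the interpolation inequality
\begin{equation}\label{Interp}
\|u\|_{b+x}\|u\|_{b+y}\le\|u\|_b\|u\|_{b+x+y}\qquad(x,y\ge0).
\end{equation}

\textbf{Step 1: time derivatives.} We prove by induction on $j$ that
\begin{equation}\label{TimeDer}
\|u^{(j)}-\cL^ju\|_s\le C_{j,s}\,\beta\|u\|_{s+3j/2}\qquad\text{for all }s\ge0 .
\end{equation}
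In each term of \eqref{Leib}, at most $j$ factors are differentiated. By Lemma \ref{Multi} and the induction hypothesis, the $\cX^s$ norm of $X_p(u^{(j_1)},\dots,u^{(j_p)})$ is at most $C_{j,s}C^p$ times a sum of products
\begin{equation}\label{Prod}
\|u\|_{s+3(j_a+1)/2}\prod_{i\ne a}\|u\|_{4+3j_i/2}.
\end{equation}
If $s+3/2<4$, we need only one product, and we choose $a$ with $j_a$ maximal.

If $s+3(j_a+1)/2\ge4$, then \eqref{Interp} with $b=4$ bounds \eqref{Prod} by $\beta^{p-1}\|u\|_{s+3(j+1)/2}$. Otherwise $j_a$ is maximal and at most $1$. Each factor with $i\ne a$ is then at most $\beta$, and the same bound holds. Summing over $p$ proves \eqref{TimeDer}. In particular, $\|u^{(l)}\|_0\simeq\|u\|_{3l/2}$.

\textbf{Step 2: the top equation.} For $j=l$, the terms of \eqref{Leib} containing $u^{(l)}$ form the linearized equation. Thus
$$
\partial_tu^{(l)}=\cL\Pi_{\le L}\cA(u)u^{(l)}+f,
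$$
where $f$ collects the terms with all $j_i\le l-1$. We claim that $\|f\|_0\le C_l\beta\|u\|_{3l/2}$.

Use \eqref{Prod} with $s=0$ and $j_a$ maximal. If $j_a\le2$, each factor with $i\neq a$ is at most $\beta$. If $j_a\ge3$, we apply \eqref{Interp} with $b=11/2$, after bounding the factors with $j_i=0$ by $\beta$. At least one $i\ne a$ has $j_i\ge1$, so the indices of these factors exceed $11/2$ by at most $\frac32(l-j_a-1)$ in total. In both cases \eqref{Prod} is at most $\beta^{p-1}\|u\|_{3l/2}$, which proves the claim.

We now apply Gr\"onwall's inequality to $\langle\cA(u)u^{(l)},u^{(l)}\rangle$, as in Lemma \ref{Weak}.
\end{proof}

\subsection{Removing the Truncation}
\begin{proposition}\label{Remove}
Let $q\ge7$, and let $\bar q=3l/2\ge2q$ with $l$ an integer. There are $\beta_0$ and $C_1\geq1$, depending on $l$, with the following property. Let $\bar u$ solve \eqref{HN} on $[-T,T]$ with $\bar u(0)=\Pi_{\le N}u_0$. Suppose that $\|u_0\|_{\bar q}$ and $\sup_t\|\bar u\|_{\bar q}$ are at most $\beta\le\beta_0$, and that
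\begin{equation}\label{Resid}
\|\Pi_{>N}u_0\|_0+\int_{-T}^T\|\Pi_{>N}X(\bar u)\|_0\,dt\le\eta\beta,\qquad C_1e^{C_1\beta T}\eta^{1/2}\le1 .
\end{equation}
Then, for every $N\le L\le\infty$, the system $(\mathrm H_L)$ with datum $\Pi_{\le L}u_0$ has a solution in $C([-T,T];\cX^q)$ of norm at most $2\beta$. The solution for $L=\infty$ is a limit of those for finite $L$.
\end{proposition}
\begin{proof}
Let $L$ be finite and let $u$ be the solution of $(\mathrm H_L)$. As long as $\|u\|_q\le2\beta$, Lemmas \ref{Weak} and \ref{Tame} give
$$
\|u-\bar u\|_0\le Ce^{C\beta T}\eta\beta,\qquad\|u-\bar u\|_{\bar q}\le Ce^{C\beta T}\beta .
$$
By interpolation, $\|u-\bar u\|_q\le Ce^{C\beta T}\eta^{1/2}\beta$, which is at most $\beta/2$ if $C_1$ is large. By continuity, these bounds hold on all of $[-T,T]$.

The solutions are thus bounded in $\cX^{\bar q}$, and their time derivatives in $\cX^0$, uniformly in $L$. By the Arzel\`a-Ascoli theorem, a subsequence converges in $C([-T,T];\cX^q)$ as $L\to\infty$. The limit solves \eqref{H}.
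\end{proof}

By Lemma \ref{Same}, it remains to solve \eqref{H}. Near zero, the change of unknown $h=\zeta+\zeta^2+\zeta^3/3$ and its inverse are analytic in the algebra $H^{s+1/2}(\Sp)$. So it suffices to estimate $u=(h,\phi)$ in $\cX^{s-1/2}$. Uniqueness follows from Lemma \ref{Weak}.

\subsection{Proof of Theorem \ref{Thm1}}
We may assume $\delta<\gamma$. Put $\theta=\delta/5$ and $q=s-1/2$, and fix $\bar q$ as in Proposition \ref{Remove}. Choose an integer $r\ge1+7/\theta$, and let $s_*=\max(s_1(r),\bar q)$.

We first convert the hypothesis on the data. The component of $\zeta_0$ of degree $n$ is $O(\eps(1+n)^{1/2}e^{-\sigma n^\gamma})$ in $L^\infty$. The degree of a product of harmonics is at most the sum of their degrees, and $n^\gamma$ is subadditive. Hence
$$
\|u_0\|_{s_*,\kappa'}\le C\eps,\qquad\kappa'(n)=\tfrac12\sigma n^\gamma .
$$

Apply Proposition \ref{Trunc} with $C\eps$ in place of $\eps$, both Sobolev indices equal to $s_*$, and
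$$
M=\eps^{-\theta},\qquad N=\lceil\eps^{-1+2\theta}\rceil,\qquad\tau=\eps^2,\qquad\kappa(n)=(n/M)^\gamma .
$$
For small $\eps$ we have $\kappa\le\kappa'/2$. So the supremum in \eqref{Hyp} is at most $\exp(-\frac14\sigma M^{\gamma/a})\le\tau$. The second condition in \eqref{Hyp} holds because its left side is $O(\eps^{-3/2+7})$. The solution $\bar u$ of \eqref{HN} with datum $\Pi_{\le N}u_0$ therefore satisfies
$$
\|\bar u(t)\|_{s_*,\kappa}\le\beta:=C\eps^{1-\theta}\qquad\text{for }|t|\le\eps^{-2}.
$$

By \eqref{Xest}, $\|\Pi_{>N}X(\bar u)\|_0\le Ce^{-\kappa(N)}\beta$. Likewise $\|\Pi_{>N}u_0\|_0\le e^{-\kappa(N)}\beta$. So the first condition in \eqref{Resid} holds with $\eta=CTe^{-\kappa(N)}$. For $T=\eps^{-1-\gamma+\delta}$ we have
$$
\kappa(N)\ge\eps^{-\gamma+3\theta},\qquad\beta T=C\eps^{-\gamma+4\theta}.
$$
Thus $\beta T+\log T=o(\kappa(N))$, and the second condition in \eqref{Resid} holds for small $\eps$. Proposition \ref{Remove} gives a solution on $[-T,T]$ with $\|u\|_{s-1/2}\le2\beta=o(\eps^{1-\delta})$. \qed

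\subsection{Proof of Theorem \ref{Thm2}}
Take $r=3$, $q=7$, $\bar q=15$, $s_*=\max(s_1(3),15)$ and $a=a(3,s_*)$. Set $C_*=s_*+1+4a$. Then $s'=s-1/2$ satisfies $s'\ge s_*+4a/\delta$, and $\|u_0\|_{s'}\le C\eps$. Write $\ell=|\log\eps|$, so that $T=\eps^{-1}\ell^{1-\delta}$.

\textbf{Step 1: existence.} Apply Proposition \ref{Trunc} with $C\eps$ in place of $\eps$, the indices $s_*$ and $s'$, and
$$
M=\ell^{\delta/2},\qquad N=\lceil\eps^{-1/4}\rceil,\qquad\tau=\ell^{-2},\qquad\kappa=\kappa'=0 .
$$
The conditions \eqref{Hyp} hold, since $M^{(s_*-s')/a}\le\ell^{-2}$ and $N^{3/2}(\eps NM)^2=O(\eps^{9/8}\ell)$. We obtain $\|\bar u\|_{s_*}\le\beta:=C\eps\ell^{\delta/2}$ on $[-T,T]$.

Since $\Pi_{>N}\cL\bar u=0$, \eqref{Xest} gives $\|\Pi_{>N}X(\bar u)\|_0\le CN^{-1}\beta^2$. As $\beta T=C\ell^{1-\delta/2}=o(\ell)$, condition \eqref{Resid} holds with $\eta=C\eps^{1/4}\ell$. Proposition \ref{Remove} gives a solution $u$ on $[-T,T]$ with $\|u\|_7\le2\beta$.

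\textbf{Step 2: persistence of regularity.} We follow Bona and Smith \cite{BS}. Step 1 also applies to the data $\Pi_{\le2^j}u_0$, and gives solutions $u^j$ of \eqref{H} with $\|u^j\|_7\le2\beta$. Fix $\bar s\in\frac32\mathbb N$ with $\bar s>s'$. Apply Lemma \ref{Weak} to $u$ and $u^j$, and Lemma \ref{Tame} to the truncated solutions that converge to $u^j$. With $G=C_se^{C_s\beta T}$, this gives
$$
\|u-u^j\|_0\le G\|\Pi_{>2^j}u_0\|_0,\qquad\|u^j\|_{\bar s}\le G\|\Pi_{\le2^j}u_0\|_{\bar s}.
$$
Hence, uniformly in $t$, the part of $u(t)$ with degrees in $[2^j,2^{j+1})$ has $\cX^{s'}$ norm at most $CGc_j$, where
$$
c_j=2^{js'}\|\Pi_{>2^j}u_0\|_0+2^{j(s'-\bar s)}\|\Pi_{\le2^j}u_0\|_{\bar s}.
$$
Summing geometric series gives $\sum_jc_j^2\le C\|u_0\|_{s'}^2$. Therefore $u\in C([-T,T];\cX^{s'})$, with norm at most $CG\eps$. Since $G=\eps^{-o(1)}$, this is $o(\eps^{1-\delta})$. \qed

\begin{remark}
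Proposition \ref{Trunc} controls the truncated system with Gevrey data for times far longer than $\eps^{-2}$. The exponent in Theorem \ref{Thm1} comes from two other restrictions. The normal form requires $\eps N\ll1$, and the degrees above $N$ are controlled only by the growth rate $e^{C\beta t}$. To go further, one would have to improve one of these two points.
\end{remark}

\end{document}
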